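\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}\newcommand{\half}{\tfrac12}
\newcommand{\scri}{\mathscr I^+}\newcommand{\bop}{{\mathrm b}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}
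\newcommand{\sB}{\mathsf B}\newcommand{\sF}{\mathsf F}
\newcommand{\su}{\mathsf u}\newcommand{\sv}{\mathsf v}\newcommand{\sw}{\mathsf w}
\newcommand{\sln}{\slashed n}\newcommand{\sle}{\slashed e}\newcommand{\slg}{\slashed g}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Polyhomogeneity for slowly decaying data]{Polyhomogeneity of perturbations of Minkowski space with arbitrarily slow decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider small initial data for the Einstein vacuum equation on $\R^3$ which approach the Euclidean data at a rate $r^{-\delta}$, for any $\delta>0$. We show that the spacetime metric is conormal on a fixed compactification of Minkowski space. If the data are polyhomogeneous, the metric is polyhomogeneous at spacelike, null, and timelike infinity, and its nonzero exponents lie in the additive semigroup generated by $1$ and the exponents of the data. This removes the assumption of Schwarzschildean asymptotics from the polyhomogeneity theorem of Hintz and Vasy; the ADM mass need not exist. The proof uses a gauge in which a congruence of uniformly accelerated curves is the same as in Minkowski space.
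\end{abstract}

\maketitle

\section{Introduction}

We prove that a small vacuum perturbation of $(3+1)$-dimensional Minkowski space has a full asymptotic expansion in every asymptotic regime as soon as its initial data have one, however slowly these data decay. Hintz and Vasy \cite{HV} obtained such expansions for data which are Schwarzschildean modulo $O(r^{-1-b})$, $b>0$. This hypothesis is built into their setup, in which the ADM mass determines both the gauge and the compactification. They point out that for more slowly decaying data the mass no longer suffices for this purpose. Here the bending of light cones is absorbed by the gauge, and one compactification serves for all data.

Let $\eta=dt^2-dx^2$, $r=|x|$, $\la\cdot\ra=(1+|\cdot|^2)^{1/2}$, and
\[
 u=t-r,\qquad v=t+r,\qquad \tau=(\la u\ra\la v\ra)^{1/2}.
\]
Blow up the future light cone at infinity in the radial compactification of $\R^4$, and let $M$ be the closure of $\{t\geq0\}$. This is the manifold with corners ${}^0\!M$ of \cite[\S2.1]{HV}. Its boundary hypersurfaces at infinity are $I^0$, $\scri$, $I^+$, with defining functions $\rho_0,\rho_I,\rho_+$. A function is \emph{conormal} if it is bounded by a fixed power of $\rho_0\rho_I\rho_+$, and remains so after application of any number of \emph{b-vector fields}, that is, smooth vector fields tangent to these three faces. It is \emph{polyhomogeneous} if it has at each face an expansion in terms $\rho^z(\log\rho)^l$, with $(z,l)$ in an index set; see \cite[\S2.2]{HV} and \S\ref{SPhg}. We call $z$ the \emph{exponent} of such a term. Index sets are finite in each half plane $\Re z<C$, and are stable under $z\mapsto z+1$ and under lowering $l$.

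For a Riemannian metric $\gamma$ and a symmetric 2-tensor $k$ on $\R^3$, put
\[
 \|(\gamma,k)\|_{N,\delta}=\sum_{j\leq N+1}\|\la r\ra^{\delta-\frac32+j}\nabla^j(\gamma-dx^2)\|_{L^2}+\sum_{j\leq N}\|\la r\ra^{\delta-\frac12+j}\nabla^jk\|_{L^2}.
\]

\begin{thm}\label{ThmMain}
For each $\delta\in(0,1)$ there is $\eps_0>0$ with the following property. Let $(\gamma,k)$ be a smooth solution of the vacuum constraint equations on $\R^3$ with
\begin{equation}\label{EqSmall}
 \eps:=\|(\gamma,k)\|_{4,\delta}<\eps_0,\qquad \|(\gamma,k)\|_{N,\delta}<\infty\ \text{ for all }N.
\end{equation}
Then the future development of $(\gamma,k)$ is given by a metric $g$ on $\{t\geq0\}$ such that:
\begin{enumerate}
\item $g$ is future causally geodesically complete and conormal on $M$. For all $j\in\N_0$ and $\kappa>0$ we have, in the orthonormal frame $En_a$ of \S\ref{SEin},
\begin{equation}\label{EqCurv}
 |\nabla^j\mathrm{Riem}(g)|\lesssim\tau^{-2-j}(1+t+r)^{-\delta+\kappa}.
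\end{equation}
In each region $\la v\ra\leq C\la u\ra$ we have $|g-\eta|\lesssim(1+t+r)^{-\delta+\kappa}$.
\item Suppose in addition that $\gamma-dx^2$ and $\la r\ra k$ are polyhomogeneous in $r^{-1}$, with an index set $\cE$ on which $\Re z>\delta$. Then $g$ is polyhomogeneous on $M$. More precisely, let $\Gamma$ be the additive semigroup generated by $1$ and the exponents of $\cE$, and let $\Gamma_0=\Gamma\cup\{0\}$. Evaluated on b-vector fields, $(1+t^2+r^2)^{-1}(g-\eta)$ has exponents in
\[
 \Gamma\ \text{ at }I^0,\qquad\Gamma_0\ \text{ at }\scri,\qquad\Gamma\ \text{ at }I^+.
\]
At $I^0$, its index set is contained in the set $\cE_0$ of nonempty finite sums of elements of $\cE$.
\end{enumerate}
\end{thm}

Sufficiently small data in \cite[Theorem~1.1]{HV} satisfy \eqref{EqSmall}; that theorem imposes smallness at the level $N=26$. Theorem~\ref{ThmMain} also admits $r^{-1}$ terms with arbitrary angular dependence, as well as slower and oscillatory terms.

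\begin{example}
Fix $z\in(\delta,1)$. Let $h$ be a smooth symmetric 2-tensor on $\R^3$ which for $r\geq1$ is homogeneous of degree $-z$ and equals $x_1^{-z}dx_2\,dx_3$ near the positive $x_1$-axis. Add a small multiple of $h$ to $dx^2$, and make the result scalar flat by a conformal change. The conformal factor is close to $1$ in the above norms and is polyhomogeneous, by the elliptic theory of \cite{Mel}. With $k=0$, this gives data as in part (2). Their Cotton tensor, a conformal invariant, has size $r^{-3-z}$ along the axis. For the data of \cite{HV} it is $O(r^{-4})$, so no change of coordinates brings this example into their class.
\end{example}

The stability of Minkowski space is due to Christodoulou--Klainerman \cite{CK}, with a proof in wave coordinates by Lindblad--Rodnianski \cite{LR}. Bieri \cite{Bie} lowered the required decay to $\delta=\half$. Shen reached all $\delta>0$ \cite{Sh1} and recently the endpoint $\delta=0$ \cite{Sh2}, with fewer derivatives than we use. Luk--Oh--Warnick \cite{LOW} treat all $\delta>0$ in a Newman--Unti gauge, and obtain almost sharp peeling for strongly decaying data. Thus \emph{global existence under \eqref{EqSmall} is known}. These theorems bound finitely many derivatives and do not provide full expansions.

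Beyond \cite{HV}, Kadar--Kehrberger \cite{KK} propagate polyhomogeneity from past to future null infinity in harmonic gauge, in a neighborhood of spacelike infinity. N\"utzi \cite{Nu} obtains a regular conformal compactification for data which approach Kerr data at a high rate. To our knowledge, Theorem~\ref{ThmMain} is the first global conormality and polyhomogeneity result in $3+1$ dimensions which prescribes no leading term for the data.

\begin{rmk}\label{RmkGauge}
Our gauge is normalized at $t=0$. As in the centre-normalized gauge of \cite{LOW}, the metric therefore has a nontrivial term of exponent $0$ at $\scri$, and the Cartesian components of $g-\eta$ need not decay there. We do not extend the Cartesian bound at $\scri$ of \cite{HV} to our class of data; convergence to flat space there is expressed by \eqref{EqCurv}. We also do not compute the (finite) powers of the logarithms at $\scri$ and $I^+$.
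\end{rmk}

\subsection{Aspects of the proof}

The unknowns are the Weyl curvature and a 1-form $B$ with values in the Poincar\'e algebra, which encodes a frame and a connection. This formulation is N\"utzi's \cite{Nu}. We impose the gauge condition $B(K)=0$, where $K$ generates the time translations of the Einstein cylinder. The integral curves of $K$ are then uniformly accelerated for $g$, as they are for $\eta$. This is a version of Friedrich's conformal Gaussian gauge \cite{Fr2}, which was applied to hyperboloidal data in \cite{LVK}. The Einstein equation becomes a transport equation coupled to the Bianchi equation.

We measure tensors in a boosted frame, the edge-b-frame of \cite{Hi}. In this frame the curvature decays, and so do all components of $B$ except for one multiple of $du$. That component never multiplies itself in the transport equation. In the Bel--Robinson energy estimate \cite{CK}, it is absorbed by a ghost weight as in \cite{Al}. That nondecaying terms at $\scri$ are harmless if they decay in $u$ is also a key point of \cite{LOW}. We obtain all higher derivative bounds from the single smallness condition \eqref{EqSmall}.

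The expansions are then derived at $I^0$, $\scri$, and $I^+$, in this order. As in \cite{HV,KK}, we remove terms by applying polynomials in dilation vector fields. At $\scri$, our model operator depends on the solution. At $I^+$, a conformal inversion (cf.\ \cite[\S4.3]{HV}) reduces the problem to Taylor expansion at the vertex of a cone.

\subsection{Outline}
In \S\ref{SCpt} we introduce coordinates and frames, and in \S\ref{SEin} the equations. The basic estimates are proved in \S\ref{SEst}. Parts (1) and (2) of Theorem~\ref{ThmMain} are proved in \S\ref{SPf} and \S\ref{SPhg}. From the literature we use only local existence theory, standard spinor identities, and elementary properties of polyhomogeneous functions.

\section{Compactification and frames}\label{SCpt}

\subsection{Coordinates and function spaces}
We use coordinates $(s,y)\in[0,\infty)\times\R^3$ on $\{t\geq0\}$, defined by
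\[
 t=\la y\ra\sinh s,\qquad x=y\cosh s.
\]
Write $y=\omega\sinh\zeta$ with $\omega\in\Sph^2$, and put $\alpha=s+\zeta$, $\beta=s-\zeta$. With $\slg$ the round metric,
\begin{equation}\label{EqEta}
 v=\sinh\alpha,\quad u=\sinh\beta,\quad\tau^2=\cosh^2s+|y|^2,\quad\eta=\tau^2(ds^2-d\zeta^2)-r^2\slg.
\end{equation}
The b-vector fields are spanned by $\pa_s$ and $\la y\ra\pa_{y_i}$; we write $\pa_\bop$ for any of these. They are also spanned by the set $\cZ$ consisting of the ten standard Killing fields and $S=t\pa_t+x\cdot\pa_x$, see \cite[\S1.1.1]{HV}. The weights
\[
 \sv=\la y\ra\cosh s,\qquad\su=\tau^2/\sv
\]
are comparable to $\la v\ra\sim(\rho_0\rho_I\rho_+)^{-1}$ and $\la u\ra\sim(\rho_0\rho_+)^{-1}$, respectively. Put $\varrho=(\la u\ra/\la v\ra)^{1/2}$. Then $e^{-s}\leq\varrho\leq1$, and $\varrho^2$ is a defining function of $\scri$ in $\zeta\geq1$.

Let $\cS$ be the space of functions which are bounded with all their b-derivatives. Let $\cC\subset\cS$ be the ring of functions which are smooth on $M$ once $\rho_I^{1/2}$ is adjoined to the smooth structure. We write $F*G$ for a bilinear expression, and $1*F$ for a linear one, with coefficients in $\cC$.

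With $d\mu=\la y\ra^{-3}dy$, let $H^N$ be the Sobolev space on $\R^3_y$ defined by $\la y\ra\pa_y$ and $d\mu$, and put
\[
 \|F\|_N(s)=\sum_{i\leq N}\|\pa_s^iF(s,\cdot)\|_{H^{N-i}}.
\]
These are the Sobolev spaces of a 3-manifold with a cylindrical end. Hence $H^2\subset L^\infty$, and
\begin{equation}\label{EqProd}
 H^i\cdot H^j\subset H^0\qquad(i,j\geq0,\ i+j\geq2).
\end{equation}
In particular, $\|FG\|_N\lesssim\|F\|_N\|G\|_{N-1}+\|F\|_{N-1}\|G\|_N$ for $N\geq3$.

The gauge will be defined by the future timelike conformal Killing field
\begin{equation}\label{EqK}
 K=\half\la u\ra^2\pa_u+\half\la v\ra^2\pa_v=\eta(\pa_t,S)S+\half\bigl(1-\eta(S,S)\bigr)\pa_t.
\end{equation}
One has $\hat K:=2\sv^{-1}K=\pa_s+(\tanh s)\,y\cdot\pa_y$. Thus $\hat K=\pa_s$ in the coordinates $(s,p)$, where $p=y/\cosh s$. Note that $\tau=\la p\ra\cosh s$.

\subsection{Vector fields and Killing fields near null infinity}
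Let $n=n_0=\tau^{-1}\pa_s$, and let $n_0,\dots,n_3$ be the image of the standard frame under the pure boost taking $\pa_t$ to $n$. We use the corresponding spin frame for spinors. Let $\cV$ be the $\cC$-span of the $\tau n_a$. In $\zeta\leq2$, it is the $\cC$-span of all b-vector fields. In $\zeta\geq1$, it is spanned by
\[
 \pa_\alpha=\la v\ra\pa_v,\qquad\pa_\beta=\la u\ra\pa_u,\qquad\sle=\tau\sln,
\]
where $r\sln$ runs over a local orthonormal frame on $\Sph^2$; here $\tau/r\sim\varrho$. Set
\[
 Y_0=y\cdot\pa_y,\qquad Y_i=\la p\ra\pa_{y_i}\quad(i=1,2,3).
\]
Then $\hat K,Y_0,\dots,Y_3$ span $\cV$, and
\begin{equation}\label{EqComm}
 [\hat K,Y_0]=0,\qquad[\hat K,Y_i]=-(\tanh s)Y_i.
\end{equation}
Let $\cV'$ be the span of $\hat K,Y_1,Y_2,Y_3$. It equals $\cV$ in $\zeta\leq2$. In $\zeta\geq1$ we have $\hat K-2\pa_\alpha\in\varrho^2\cC\pa_\zeta$, so $\cV'$ is spanned there by $\pa_\alpha,\varrho\pa_\beta,\sle$. Equivalently,
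\begin{equation}\label{EqVprime}
 \cV'=\{X\in\cV\colon Xu\in\varrho\la u\ra\cC\}\qquad(\zeta\geq1).
\end{equation}

Let $\fp$ be the Lie algebra of Killing fields $T+\Lambda S$ of $\eta$, written $(T,\Lambda)$ with $T\in\R^4$ and $\Lambda\in\mathfrak{so}(\eta)$. For a $\fp$-valued function $P=(T,\Lambda)$, we define $\cL_P$ at each point as the Lie derivative along the Killing field which is the value of $P$ at that point. Thus $\cL_PY=\pa_{T+\Lambda S}Y-\Lambda Y$ for a vector field $Y$, where $\pa$ is the flat connection.

Let $\fP$ be the sum of the $\cC$-span of the spatial rotations and the module
\[
 \fP_e=\{(T,\Lambda)\colon T\in\cV,\ \Lambda\cV\subset\cV\}.
\]
Put $L=\pa_t+\pa_r$ and $\underline L=\pa_t-\pa_r$, so that $2n=\varrho^{-1}L+\varrho\underline L$. Since $\pa_r\wedge\sln$ is a rotation, a basis of $\fP$ in $\zeta\geq1$ is
\begin{equation}\label{EqPolar}
 \text{the rotations},\quad\pa_t\wedge\pa_r,\quad\varrho^{-1}L\wedge\sln,\quad\text{and the translations }\la u\ra\pa_u,\ \tau\sln,\ \la v\ra\pa_v.
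\end{equation}
For the same reason, the rotations, the $n\wedge n_i$, and the translations $\tau n_a$ form a global basis $P_1,\dots,P_{10}$ of $\fP$, and constant elements of $\fp$ belong to $\fP$.

\begin{lemma}\label{LemmaStr}
\begin{enumerate}
\item For $P\in\fP$, the operator $\cL_P$ acts on components of tensors and spinors in the frame $n_a$ as a scalar b-vector field plus a matrix, both with coefficients in $\cC$. The same holds for $\pa_X$, $X\in\cV$.
\item $[Z,\cV']\subset\cV'$ for $Z\in\cZ$.
\item $\cL_PK\in\sv\cV'$ for $P\in\fP$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\zeta\leq2$ all claims are immediate, so let $\zeta\geq1$. Flat derivatives of $\pa_\alpha,\pa_\beta,\sle$ along one another have coefficients $u/\la u\ra$, $v/\la v\ra$, $\la u\ra/r$, $\la v\ra/r$, $\tau/r$, up to smooth functions of $\omega$. So $\pa_X\cV\subset\cV$ for $X\in\cV$. Since $S\in\cV$, this gives (1) for $\pa_X$ and for $P\in\fP_e$. For rotations, (1) follows from the rotational equivariance of the frame.

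For a Killing field $Z=(T,\Lambda)$ we have
\[
 Zu=f_0(\omega)+uf_1(\omega),\qquad f_0=\eta(T,L),\quad f_1=\half\eta(\Lambda\underline L,L),
\]
and $Su=u$ has the same form. For $X\in\cV'$ we have $X\omega\in\varrho\,\cC$, so $Z(Xu)-X(Zu)\in\varrho\la u\ra\cC$. Together with (1) and \eqref{EqVprime}, this proves (2).

Rotations commute with $K$, so for (3) let $P\in\fP_e$. We have $\pa_t\in\su^{-1}\cV$ and $\eta(\cV,\cV)\subset\tau^2\cC$. The last expression in \eqref{EqK} therefore shows that $K$ and $\pa_XK$, $X\in\cV$, lie in $\sv\cV$. Hence $\cL_PK\in\sv\cV$. Moreover $f_0\in\la u\ra\cC$ and $f_1\in\cC$ for such $P$, so
\[
 (\cL_PK)u=u(f_0+uf_1)-\half\la u\ra^2f_1\in\la u\ra^2\cC=\sv\varrho^2\la u\ra\cC.\qedhere
\]
\end{proof}

\section{The gauge-fixed Einstein equation}\label{SEin}

\subsection{Unknowns and gauge}
For a $\fp$-valued 1-form $B$ and a vector field $X$, define the operator
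\[
 D_X=\pa_X-\cL_{B(X)}
\]
on tensors and spinors. On functions it is a vector field $EX$. If the endomorphism $E$ is invertible, then $g(EX,EY)=\eta(X,Y)$ defines a metric, and $\nabla_{EX}EY=ED_XY$ defines a connection compatible with it. Conversely, an orthonormal frame $E\pa_a$ and a metric connection determine $B$, since a Killing field is determined by its value and derivative at one point.

Viewing $X$ as a translation-valued function, we have $D_X=\cL_{X-B(X)}$. Using $[\cL_Z,\cL_{Z'}]=\cL_{[Z,Z']}$ for $Z,Z'\in\fp$, we find $[D_X,D_Y]-D_{D_XY-D_YX}=\cL_{\Omega(X,Y)}$, where
\[
 \Omega(X,Y)=-(EX)B(Y)+(EY)B(X)+B(D_XY-D_YX)+[B(X),B(Y)]_\fp.
\]
Put $\jmath\Lambda=(\Lambda S,-\Lambda)$, so that $\cL_{\jmath\Lambda}$ is the algebraic action of $\Lambda$. Let $W$ be a tensor with the symmetries and vanishing traces of a Weyl tensor of $\eta$, and let $\psi_{ABCD}$ be the corresponding symmetric spinor. The \emph{full system} is
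\begin{equation}\label{EqFull}
 \Omega=\jmath W,\qquad D^{AA'}\psi_{ABCD}=0.
\end{equation}
The first equation says that $\nabla$ is torsion free with curvature $W$, so that $g$ is a vacuum metric. The second is the Bianchi identity \cite{PR}.

We impose $B(K)=0$, so $EK=K$. Inserting $X=K$ into $\Omega=\jmath W$ gives
\begin{equation}\label{EqTr}
 (\cL_{\hat K}B)(Y)=2\sv^{-1}B(\cL_{B(Y)}K)-\jmath W(\hat K,Y).
\end{equation}
Conversely, \eqref{EqTr} implies that $\cL_{\Omega(K,Y)}$ annihilates functions, that is, $(\cL_KE)Y=E(\cL_{B(Y)}K)$. Writing $B=\sum B^\mu\otimes P_\mu$, we get
\begin{equation}\label{EqDet}
 \hat K\det E=(\det E)\sum_\mu B^\mu(2\sv^{-1}\cL_{P_\mu}K).
\end{equation}
So $E$ remains invertible if it is invertible initially.

For a real 1-form $\xi$, put $\xi\cdot\psi=\xi^{AA'}\psi_{ABCD}$, and let $\cD\psi=\pa^{AA'}\psi_{ABCD}$. Define
\[
 (f,\psi)=\tau^5f^{A'}{}_{BCD}\,\bar\psi_{A'B'C'D'}\,n^{BB'}n^{CC'}n^{DD'},\qquad q_\xi(\phi,\psi)=(\xi\cdot\phi,\psi).
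\]
The form $q_\xi$ is Hermitian. It is nonnegative if $\xi$ is future causal, and positive if $\xi$ is future timelike. We write $q_\xi(\psi)=q_\xi(\psi,\psi)$. This equals $\tau^5Q(\xi,n,n,n)$, where $Q=\psi\bar\psi$ is the Bel--Robinson tensor, which is symmetric, trace-free, and nonnegative on future causal vectors \cite{PR}.

We use the following components:
\begin{itemize}
\item $\Psi$ denotes the components of $\tau^2\psi$ in the boosted frame, with $|\Psi|^2=q_{ds}(\psi)$;
\item $\sB$ denotes the functions $B^\mu(\tau n_i)$, $i=1,2,3$;
\item $\sB'$ denotes the functions $B^\mu(Y_i)$, $i=1,2,3$.
\end{itemize}
Since $B(K)=0$, the values of $B^\mu$ on $\cV$ are of the form $1*\sB$, and those on $\cV'$ are of the form $1*\sB'$.

\subsection{The initial value problem}
The \emph{reduced system} consists of \eqref{EqTr} and the equations $(D^{AA'}\psi_{ABCD},\phi)=0$ for all symmetric $\phi$, as in \cite{Fr1}. The principal symbol of the latter at $\xi$ is $q_{\xi\circ E}$. If $\xi$ is bounded on b-vector fields, then $\xi\circ E-\xi$ is $O(|\sB|)$ on the $\tau n_a$. So for $|\sB|$ small, the system is symmetric hyperbolic with respect to both $s$ and $\tilde s=s+\half\log\la y\ra$.

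At $t=0$, we take $E\pa_t=\pa_t$ to be the unit normal, and $E\pa_i=(\gamma^{-1/2})_i^j\pa_j$. The connection coefficients of this frame in spatial directions are determined by $(\gamma,k)$. Together with $B(K)=0$, they determine $B$. The Gauss--Codazzi equations determine $W$. Computing $s$-derivatives from the reduced system and using \eqref{EqProd}, we obtain
\begin{equation}\label{EqData}
 \|\sv^\delta(\sB,\Psi)\|_3(0)\lesssim\eps,\qquad\|\sv^\delta(\sB,\Psi)\|_N(0)<\infty\ \text{ for all }N.
\end{equation}
In case (2) of Theorem~\ref{ThmMain}, the data of $(\sB,\Psi)$ are polyhomogeneous with index set $\cE_0$.

For bounded $s$, the coefficients of the system for $(\sB,\Psi)$ are bounded with all b-derivatives, so the local theory of quasilinear symmetric hyperbolic systems applies \cite{Ka}. There is a smooth solution for short time, and solutions are locally unique. The solution continues, with all norms in \eqref{EqData} finite, as long as $|\sB|$ stays small and $\|(\sB,\Psi)\|_3$ stays bounded.

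\begin{lemma}
As long as $|\sB|$ is small, this solution satisfies \eqref{EqFull}, and $g$ has initial data $(\gamma,k)$.
\end{lemma}

\begin{proof}
Suppose the closed set of points having no neighborhood on which \eqref{EqFull} holds is nonempty. The proper function $\tilde s$ attains its minimum on this set at some point $o$. Let $\Sigma=\{t=0\}$ if $t(o)=0$, and $\Sigma=\{\tilde s=\tilde s(o)\}$ otherwise. In the second case, \eqref{EqFull} holds on and below $\Sigma$. In both cases, $\Sigma$ carries vacuum initial data near $o$, and an orthonormal frame $e_a=E\pa_a$.

Take a local vacuum development of these data \cite{CB}. For each integral curve $c$ of $K=K^a\pa_a$ starting on $\Sigma$, solve in this development the ordinary differential equations
\[
 \dot{\tilde c}=K^a(c)\,e_a,\qquad\nabla_{\dot{\tilde c}}\,e_a=0,
\]
with the same initial point and frame. Since $K^ae_a$ is timelike, the map $c\mapsto\tilde c$ is a local diffeomorphism. Pulling back gives a solution of \eqref{EqFull} with $B(K)=0$. On $\Sigma$, the pair $(B,W)$ of such a solution is determined by the frame and the two fundamental forms. It therefore has the same Cauchy data as our solution. By local uniqueness the two agree near $o$, a contradiction.
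\end{proof}

\subsection{Structure of the nonlinear terms}
Let $F$ be the right hand side of \eqref{EqTr}, with components $\sF,\sF'$ defined as for $B$. For $Y\in\cV$, the term $\jmath W(\hat K,Y)$ is a combination of elements of $\fP_e$ with coefficients $1*\Psi$. So Lemma~\ref{LemmaStr}(3) gives
\begin{equation}\label{EqNull}
 \sF=\sB*\sB'+1*\Psi,\qquad\sF'=\sB'*\sB'+1*\Psi.
\end{equation}

The Bianchi equation reads $\cD\psi=\sum B^\mu\cdot\cL_{P_\mu}\psi$. Let $\cL_S$ act on Cartesian components as $S$ on $\psi$, and as $S+1$ on 1-forms and on $\cD\psi$. Then each $\cL_Z$, $Z\in\cZ$, commutes with $\cD$ and obeys the Leibniz rule for $\xi\cdot\psi$. Since $\cZ$ spans the b-vector fields, Lemma~\ref{LemmaStr}(1) lets us write
\begin{equation}\label{EqBianchi}
 \cD\psi=\sum_{Z\in\cZ}\xi_Z\cdot\cL_Z\psi+\sum_\mu B^\mu\cdot M_\mu\psi.
\end{equation}
Here the $\xi_Z$ are real $\cC$-linear combinations of the $B^\mu$, and the $M_\mu$ have entries in $\cC$ in the boosted frame.

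\section{Global estimates}\label{SEst}

We fix $a=\delta/2$ and $c=\delta/4$.

\subsection{Estimate for the curvature}

\begin{lemma}\label{LemmaEn}
Let $w=w_1(u)w_2(v)$, with $w_1,w_2\geq0$ nonincreasing and locally Lipschitz. For any symmetric spinor field $\psi$ for which the integrals converge locally uniformly in $s$,
\[
 \frac d{ds}\int w\sv^2|\Psi|^2d\mu\leq\int\sv^2\bigl(w_1'w_2\,q_{du}(\psi)+2w\Re(\cD\psi,\psi)\bigr)d\mu.
\]
\end{lemma}

\begin{proof}
By \eqref{EqEta},
\begin{equation}\label{EqDef}
 \cL_{\pa_s}\eta=2\tau^{-2}\tanh s\,\bigl(\cosh^2s\;\eta-|y|^2r^2\slg\bigr).
\end{equation}
Let $J$ be the vector field dual to $Q(\cdot,\pa_s,\pa_s,\pa_s)$. As $Q$ is trace-free, the contraction of $Q(\cdot,\cdot,\pa_s,\pa_s)$ with $\eta$ vanishes, and its contraction with $r^2\slg$ is $Q(L,\underline L,\pa_s,\pa_s)\geq0$. Thus \eqref{EqDef} contributes a nonpositive term to the divergence of $J$, and
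\[
 \tau^2\operatorname{div}_\eta(wJ)\leq q_{dw}(\psi)+2w\Re(\cD\psi,\psi).
\]
Now use $q_{dv}\geq0$ and $\tau^2Js=|\Psi|^2$, and integrate against the volume form $\tau^2\sv^2ds\,d\mu$ of $\eta$.
\end{proof}

\begin{prop}\label{PropEn}
There is $\bar\eps>0$ such that the following holds if, for some $\eps_1\leq\bar\eps$, our solution satisfies
\begin{equation}\label{EqBoot}
 \|\su^a\sB\|_3+e^{cs}\|\sB'\|_3\leq\eps_1\qquad(0\leq s<s_*).
\end{equation}
All constants are independent of $s_*$.
\begin{enumerate}
\item $\|\sv^\delta\Psi\|_3(s)\lesssim e^{C\eps_1s}\|\sv^\delta\Psi\|_3(0)$.
\item For every $N\geq0$ and $\kappa>0$, there is a function $\cN(s)$, comparable to $\|\sv^\delta\Psi\|_N(s)$, with
\[
 \cN'\leq(\kappa+Ce^{-cs})\cN+CR_N,\qquad R_N=\sum_{\substack{i\leq N,\ j\leq N-1\\ i+j\leq N+1}}\bigl\|\sv^\delta|\pa_\bop^i\sB|\,|\pa_\bop^j\Psi|\bigr\|_{H^0}.
\]
Here the constants depend on $N$ and $\kappa$.
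\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi_I=\cL_{Z_1}\cdots\cL_{Z_j}\psi$, with $j\leq N$ and $Z_i\in\cZ$. Then $|\Psi_*|^2:=\sum_I|\Psi_I|^2$ is comparable to $\sum_{j\leq N}|\pa_\bop^j\Psi|^2$. Commuting \eqref{EqBianchi} gives
\[
 \cD\psi_I=\sum_Z\xi_Z\cdot\cL_Z\psi_I+f_I+f'_I.
\]
The term $f_I$ collects the contributions with $N$ derivatives on $\psi$. It is a sum of terms $\xi\cdot\phi$ with $|\Phi|\lesssim|\Psi_*|$, where $\xi$ is one of $\xi_Z,B^\mu$ or a first Lie derivative of these along $\cZ$. The remaining terms $f'_I$ satisfy $\|\sv^\delta\tau^3f'_I\|_{H^0}\lesssim R_N$.

Put $\nu=du/\la u\ra$. By \eqref{EqBoot}, Sobolev embedding, and Lemma~\ref{LemmaStr}(2), each of these 1-forms $\xi$ is $O(\eps_1\la u\ra^{-a})$ on $\cV$ and $O(\eps_1e^{-cs})$ on $\cV'$. Subtracting $\xi(\pa_\beta)\nu$ in $\zeta\geq1$ leaves a 1-form which is $O(\eps_1e^{-cs})$ on $\cV$. The Cauchy--Schwarz inequality for $q_\nu$ then gives
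\begin{equation}\label{EqCS}
 |q_\xi(\phi,\psi)|\lesssim\eps_1\la u\ra^{-a}q_\nu(\phi)^{1/2}q_\nu(\psi)^{1/2}+\eps_1e^{-cs}|\Phi||\Psi|.
\end{equation}
For $\phi=\psi$, the same bound holds if one factor $n$ in $q_\xi$ is replaced by a vector $X$ with bounded components in the frame $n_a$, since $Cn\pm X$ is future timelike for large $C$.

Apply Lemma~\ref{LemmaEn} to $\psi_I$ with
\[
 w=\la v\ra^{2\delta-2}\exp\Bigl(-A\int_{-\infty}^u\la u'\ra^{-1-2a}du'\Bigr),\qquad A\geq0.
\]
Then $\sw:=w\sv^2\sim\sv^{2\delta}$, and the $w_1'$ term is $-A\sw\la u\ra^{-2a}q_\nu(\psi_I)$. By the Leibniz rule, $2\Re q_{\xi_Z}(\cL_Z\psi_I,\psi_I)$ equals $Z(q_{\xi_Z}(\psi_I))$ up to terms obeying \eqref{EqCS}. We integrate $Z$ by parts with respect to $ds\,d\mu$, for which its divergence is bounded. This replaces the energy by
\[
 \cN^2=\sum_I\int\sw\Bigl(|\Psi_I|^2-\sum_Z(Zs)\,q_{\xi_Z}(\psi_I)\Bigr)d\mu,
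\]
which lies between $\half$ and $2$ times $\int\sw|\Psi_*|^2d\mu$ if $\bar\eps$ is small, independently of $N$ and $A$. Note that $|Z\sw|\lesssim(1+A\la u\ra^{-2a})\sw$. With $q_*=\sum_Iq_\nu(\psi_I)\lesssim|\Psi_*|^2$, we arrive at
\begin{align*}
 (\cN^2)'\leq\int\sw\Bigl(&-A(1-C_0\eps_1)\la u\ra^{-2a}q_*+C_N\eps_1\la u\ra^{-a}q_*^{1/2}|\Psi_*|\\
 &+C_N\eps_1(1+A)e^{-cs}|\Psi_*|^2\Bigr)d\mu+C_NR_N\cN.
\end{align*}
The constant $C_0$ comes only from the $\xi_Z$, so it is independent of $N$ and $A$. Require $C_0\bar\eps\leq\half$. Given $N$ and $\kappa$, the first two terms of the integrand add up to at most $\kappa|\Psi_*|^2$ if $A$ is large. This proves (2). For (1), take $N=3$ and $A=0$, and note that $R_3\lesssim\eps_1\cN$ by \eqref{EqProd}.
\end{proof}

\subsection{Estimate for the transport equation}

\begin{lemma}\label{LemmaDil}
For $0<\lambda\leq1$, put $\ell=\lambda\la y\ra/\la\lambda y\ra\in[\lambda,1]$. If $N\geq2$ and $\theta>0$, then $\|\ell^\theta f(\lambda\,\cdot)\|_{H^N}\lesssim\|f\|_{H^N}$ uniformly in $\lambda$.
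\end{lemma}

\begin{proof}
All b-derivatives of $\log\ell$ of positive order are uniformly bounded. On $|y|\geq\lambda^{-1}$, the claim follows from dilation invariance. Cover the rest by the unit ball and dyadic annuli $|y|\sim2^j\leq\lambda^{-1}$. After rescaling each piece to unit size, we must estimate $f(\lambda'\cdot)$ on a subset of $\{|y|\leq2\}$, where $\lambda'=2^j\lambda\sim\ell$. The $H^N$ norm of this function is $\lesssim\|f\|_{H^N}$. Indeed, derivatives of order $i\geq2$ gain a factor $(\lambda')^{i-3/2}$, and for $i=0,1$ we use $H^2\subset L^\infty\cap W^{1,6}$. The sum of $(2^j\lambda)^{2\theta}$ over these $j$ is bounded.
\end{proof}

\begin{prop}\label{PropTr}
Let $B(K)=0$ and $\cL_{\hat K}B=F$. For $N\geq2$ and $0\leq b<1$,
\begin{align*}
 \|\su^b\sB\|_N(s)&\lesssim\|\su^b\sB\|_N(0)+\int_0^s\|\su^b\sF\|_N\,ds'+\|\su^b\sF\|_{N-1}(s),\\
 \|\sB'\|_N(s)&\lesssim e^{-s/2}\|\sB'\|_N(0)+\int_0^se^{-(s-s')/2}\|\sF'\|_N\,ds'+\|\sF'\|_{N-1}(s).
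\end{align*}
\end{prop}

\begin{proof}
The integral curve of $\hat K$ through $(s,y)$ passes through $(s',\lambda y)$, where $\lambda=\cosh s'/\cosh s$. Let $\lambda_0=1/\cosh s$. By \eqref{EqComm}, we have the identities of $\fp$-valued functions
\begin{equation}\label{EqDuh}
\begin{split}
 B(Y_0)(s,y)&=B(Y_0)(0,\lambda_0y)+\int_0^sF(Y_0)(s',\lambda y)\,ds',\\
 B(Y_i)(s,y)&=\lambda_0B(Y_i)(0,\lambda_0y)+\int_0^s\lambda F(Y_i)(s',\lambda y)\,ds'.
\end{split}
\end{equation}
Call a function of $y$ \emph{admissible} if it is bounded with all b-derivatives, uniformly in $0\leq s'\leq s$. A prime on $u,v,\su,\sv,\tau,\varrho$ will denote evaluation at $(s',\lambda y)$. Since $p$ is constant along the curve,
\[
 \su'/\su=\ell,\qquad\tau'/\tau=\lambda,\qquad\sv'\leq\sv.
\]
Also $\varrho\leq\varrho'$, because $(1-\varrho^2)/(1+\varrho^2)=\tanh s\tanh\zeta$.

The matrix expressing the $P_\mu(s',\lambda y)$ in terms of the $P_\mu(s,y)$ is admissible. For $|y|\leq2$ this is clear. For $|y|\geq1$, pass at both points to the basis \eqref{EqPolar}, which is an admissible change. As $\omega$ is constant, the matrix becomes diagonal, with entries $1$, $\varrho/\varrho'$, $\la u'\ra/\la u\ra$, $\tau'/\tau$, $\la v'\ra/\la v\ra$. These are bounded and have bounded logarithmic b-derivatives.

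Next, evaluate the identity $\la y\ra^2Y_0=|y|^2Y_0+\la p\ra^{-1}\sum y_iY_i$ at $(s',\lambda y)$. It shows that the components of $F(Y_0)(s',\lambda y)$ are $\ell$ times an admissible combination of $\sF(s',\lambda y)$. The function $\lambda/\ell$ is admissible too. So, after multiplication by $\su^b$, both integrands in \eqref{EqDuh} are admissible multiples of $\ell^{1-b}(\su^b\sF)(s',\lambda y)$. Without the weight, the second integrand is an admissible multiple of $\lambda^{1/2}\ell^{1/2}\sF'(s',\lambda y)$, and $\lambda\leq2e^{-(s-s')}$. The initial terms have the same form.

Lemma~\ref{LemmaDil} now gives the estimates for the $H^N$ norms. The $s$-derivatives follow inductively from the equation, using $\pa_s=\hat K-(\tanh s)Y_0$ and $\hat KP_\mu\in\fP$; the latter is visible from \eqref{EqPolar}.
\end{proof}

\section{Proof of global stability and conormality}\label{SPf}

We prove part (1) of Theorem~\ref{ThmMain}. We may assume $\eps>0$. Since $\su\leq\sv$ and $\sv\geq\cosh s$,
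\begin{equation}\label{EqGain}
 \|\su^a\Psi\|_N\lesssim e^{-2cs}\|\sv^\delta\Psi\|_N.
\end{equation}

\emph{Global existence.} Assume \eqref{EqBoot} with $\eps_1=\eps^{1/2}$. For small $\eps$, Proposition~\ref{PropEn}(1) gives $\|\sv^\delta\Psi\|_3\lesssim\eps e^{cs}$. By \eqref{EqNull} and \eqref{EqGain}, $\|\su^a\sF\|_3\lesssim\eps e^{-cs}$. Proposition~\ref{PropTr} then improves the right hand side of \eqref{EqBoot} to $C\eps$. By continuity the solution is global, and the bounds
\begin{equation}\label{EqInd}
 \|\sv^\delta\Psi\|_N\lesssim e^{cs},\qquad\|\su^a\sB\|_N\lesssim1,\qquad\|\sB'\|_N\lesssim e^{-cs}
\end{equation}
hold for $N=3$.

\emph{Higher derivatives.} Let $N\geq4$, and assume \eqref{EqInd} for $N-1$. Take $\cN$ from Proposition~\ref{PropEn}(2) with $\kappa=c/2$, and put $X=e^{-cs}\cN$. By \eqref{EqNull}, \eqref{EqProd}, and \eqref{EqGain}, we have $\|\su^a\sF\|_{N-1}\lesssim e^{-cs}$ and
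\[
 \|\sF'\|_N\lesssim e^{-cs}(\|\sB'\|_N+X),\qquad\|\su^a\sF\|_N\lesssim e^{-cs}(\|\su^a\sB\|_N+X)+\|\sB'\|_N.
\]
Proposition~\ref{PropTr} and Gr\"onwall's inequality give, in turn,
\[
 \|\sB'\|_N\lesssim e^{-cs}+\int_0^se^{-(s-s')/2}e^{-cs'}X\,ds',\qquad\|\su^a\sB\|_N\lesssim1+\int_0^se^{-cs'}X\,ds'.
\]
Since $N\geq4$, \eqref{EqProd} gives $R_N\lesssim\|\sB\|_N\|\sv^\delta\Psi\|_{N-1}$. Therefore
\[
 X'\leq(-c/2+Ce^{-cs})X+C\Bigl(1+\int_0^se^{-cs'}X\,ds'\Bigr).
\]
It follows that $X\lesssim1+\int_0^se^{-cs'}X\,ds'$, so $X$ is bounded. This proves \eqref{EqInd} for all $N$, with no further restriction on $\eps$.

\emph{Decay rates.} Now that $\sB\in\cS$, we have $R_N\lesssim\|\sv^\delta\Psi\|_{N-1}$, while $R_0=0$. Proposition~\ref{PropEn}(2) and induction from $N=0$ give $\|\sv^\delta\Psi\|_N\lesssim e^{\kappa s}$ for all $N$ and $\kappa>0$. For $0\leq b<\delta$, we then have
\[
 \|\su^b\sF\|_N\lesssim e^{-cs}\|\su^b\sB\|_N+e^{-(\delta-b-\kappa)s}.
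\]
So $\|\su^b\sB\|_N$ is bounded, by Proposition~\ref{PropTr} and Gr\"onwall's inequality. In summary, for all $\kappa>0$,
\begin{equation}\label{EqCon}
 \Psi\in\sv^{-\delta+\kappa}\cS,\qquad\sB\in\su^{-\delta+\kappa}\cS,\qquad\sB'\in e^{-cs}\cS.
\end{equation}

By Lemma~\ref{LemmaStr}(1), $D_{\tau n_a}$ is a b-differential operator with coefficients in $\cS$. This gives \eqref{EqCurv}. By \eqref{EqDet} and Lemma~\ref{LemmaStr}(3), $\hat K\log\det E=1*\sB'$, so integration along $\hat K$ shows $\log\det E\in\cS$. In a frame of b-vector fields, $E-1=\rho_I^{-1/2}(1*\sB)$. By Cramer's rule, $E^{-1}-1\in\rho_I^{-2}\su^{-\delta+\kappa}\cS$. Hence $g$ is conormal, with the stated bound away from $\scri$.

\emph{Completeness.} Along causal curves of $g$ we have $|dy/ds|\lesssim\la y\ra$, so the level sets of $s$ are Cauchy hypersurfaces. Let $EU$ be the velocity of a future inextendible causal geodesic with affine parameter $\lambda$, and put $e=\eta(U,\pa_s)>0$. Then $ds/d\lambda\sim e/\tau^2$. By \eqref{EqDef} and Lemma~\ref{LemmaStr}(1),
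\[
 \frac{de}{d\lambda}=\half(\cL_{\pa_s}\eta)(U,U)-\eta(U,\cL_{B(U)}\pa_s)\leq\eta(U,U)+C\eps\,e\frac{ds}{d\lambda},
\]
and $\eta(U,U)$ is constant. Suppose $\lambda$ is bounded. Then $e\lesssim\exp(C\eps s)$. Since $\tau\geq\cosh s$, the derivative $ds/d\lambda$ is bounded. So the geodesic and its velocity stay in a compact set, contradicting inextendibility. The spacetime is thus future causally geodesically complete, and is therefore the whole future development. \qed

\section{Polyhomogeneity}\label{SPhg}

Let $\cA^{m_0,m_I,m_+}=\bigcap_{\kappa>0}\rho_0^{m_0-\kappa}\rho_I^{m_I-\kappa}\rho_+^{m_+-\kappa}\cS$. We say that its elements have \emph{weight} $m_H$ at the face $H$. We write $f=O_H(m)$ if, near $H$, the function $f$ has weight $m$ at $H$ and weight $0$ at the other faces.

A function $f\in\cA^{0,0,0}$ has an \emph{expansion of order $m$} at $H$ if it is a finite sum of terms $\rho_H^z(\log\rho_H)^lf_{z,l}$ modulo $O_H(m)$, with $f_{z,l}$ functions on $H$ of weight $0$ at $\pa H$. Integration in $\rho_H$ shows that this is equivalent to
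\begin{equation}\label{EqTest}
 P(\rho_H\pa_{\rho_H})f=O_H(m)
\end{equation}
for a polynomial $P\neq0$. The exponents are roots of $P$, and $l$ is less than the multiplicity. For exponent sets stable under $z\mapsto z+1$, the choice of collar neighborhood is irrelevant. A \emph{full expansion} is one of every order. Polyhomogeneity on $M$ means that there is a full expansion at every face \cite[\S2.2]{HV}.

If two functions of weight $m_1$ at $H$ have expansions of order $m$, their product has one of order $m+m_1$. We also need to transfer information between faces.

\begin{lemma}\label{LemmaInt}
Suppose $f$ has a full expansion at $H$. Suppose also that, near the corner with an adjacent face $H'$, it has weight $m$ at $H'$ and some weight at $H$. Then all coefficients and remainders of the expansion at $H$ have weight $m$ at $H'$.
\end{lemma}

\begin{proof}
Fix $m_1$ and $\kappa>0$. Choose $P$ with $P(\rho_H\pa_{\rho_H})f=O_H(m_2)$, where $m_2$ is very large. This function also has weight $m$ at $H'$, with a weight at $H$ independent of $m_2$. A weighted geometric mean of the two bounds puts it in $\rho_H^{m_1}\rho_{H'}^{m-\kappa}\cS$. Now integrate from a level set $\rho_H=\mathrm{const}>0$, near which $f$ has weight $m$ at $H'$. This gives an expansion of order $m_1$ with weight $m-\kappa$ at $H'$. Its coefficients are unique, and $\kappa$ is arbitrary.
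\end{proof}

We now assume the data are polyhomogeneous, and put $U=(\sB,\Psi)$. By \eqref{EqCon}, $U\in\cA^{\delta,0,\delta}$.

\subsection{Asymptotics at spacelike infinity}
We work in $u\leq-C$, with coordinates $\rho_0=e^\beta$, $s$, $\omega$. Equations \eqref{EqTr} and \eqref{EqBianchi} take the form
\[
 \mathbf LU=\sB*U+\sB*\pa_\bop U,
\]
where $\mathbf LU$ consists of the components of $\cL_{\hat K}B+\jmath W(\hat K,\cdot)$ and of $\tau^3\cD\psi$. The operator $\mathbf L$ is a b-differential operator with coefficients in $\cC$.

\emph{Claim.} If $U'=O_{I^0}(\delta)$, $\mathbf LU'=O_{I^0}(m)$ with $m\geq\delta$, and the data of $U'$ have weight $m$, then $U'=O_{I^0}(m)$.

For the curvature part, commute with $\cZ$ and apply Lemma~\ref{LemmaEn} with $w_2=\la v\ra^{-2-2\kappa}$. Take $w_1$ supported in $u\leq-C$ and equal to $\min(|u|,R)^{2m-2\kappa}$ for $u\leq-2C$. The weighted norm of the source on a slice is $O(e^{-\kappa s/2})$ uniformly in $R$. So the energies are bounded, and we let $R\to\infty$ and use Sobolev embedding. For the part $B$, use \eqref{EqDuh} and the admissibility statements after it, noting that $\rho_0\sim|p|^{-1}$ is essentially constant along $\hat K$ and that $\rho_I\sim e^{-2s}$. This proves the claim.

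Suppose now that $U$ has an expansion of order $m\geq\delta$ with index set $\cE_0$ and remainder $\tilde U$. For $m=\delta$ this is trivially true. Put $m'=m+\delta$. The quadratic terms have expansions of order $m'$ with index set $\cE_0$. Hence so does $\mathbf L\tilde U$, and so do the data of $\tilde U$; both have weight $m$. The operator
\[
 P=\prod_{(z,l)\in\cE_0,\ m\leq\Re z<m'}(\rho_0\pa_{\rho_0}-z)
\]
raises their weight to $m'$. The coefficients of $[\mathbf L,P]$ vanish at $I^0$, and $m'\leq m+1$. So the claim applies to $P\tilde U$ and gives $P\tilde U=O_{I^0}(m')$. By induction, $U$ has a full expansion at $I^0$ with index set $\cE_0$.

\subsection{Asymptotics at null infinity}\label{SsScri}
We work in $s,\zeta\geq C$, with coordinates $\rho_I=e^{-\alpha}\la u\ra$, $\beta$, $\omega$. Then $\vartheta:=\rho_I\pa_{\rho_I}=-\pa_\alpha$. Let $\psi_0,\dots,\psi_4$ be the Newman--Penrose components of $\psi$ with respect to $L,\underline L$. Up to constant factors, the components of $\cD\psi$ are \cite[\S4.12]{PR}
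\begin{equation}\label{EqNP}
\begin{aligned}
 &r^{j-5}\pa_v(r^{5-j}\psi_j)-r^{-1}\slashed D\psi_{j-1}&&(1\leq j\leq4),\\
 &r^{-j-1}\pa_u(r^{j+1}\psi_j)-r^{-1}\slashed D\psi_{j+1}&&(0\leq j\leq3),
\end{aligned}
\end{equation}
where $\slashed D$ stands for first order operators on $\Sph^2$. The components of $\xi\cdot\phi$ corresponding to the first line involve only $\xi(\pa_v)$ and $\xi(\sln)$. The boosted components of $\tau^2\psi$ are $\Psi_j=\varrho^j\la v\ra^2\psi_j$.

In this subsection we expand $B$ in the basis \eqref{EqPolar}. Its $\mu$-th element is $\varrho^{-i_\mu}$ times a function of $(u,\omega)$, with $i_\mu\in\{0,1,2\}$. Write $\pa U$ for $(U,\pa_\bop U)$. The Bianchi equation, \eqref{EqNP}, and \eqref{EqNull} give
\begin{subequations}
\begin{align}
 (\vartheta-3+j/2)\Psi_j&=\varrho*\pa U+\sB'*\pa\Psi\qquad(1\leq j\leq4),\label{EqSa}\\
 (\vartheta-(i_\mu+1)/2)B^\mu(\sle)&=\varrho*\pa U+\sB'*\sB'+1*\Psi,\label{EqSb}\\
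 (\vartheta-i_\mu/2)B^\mu(\pa_\beta)&=\varrho*\pa U+\sB*\sB'+1*\Psi.\label{EqSc}
\end{align}
\end{subequations}
Here $\sB'$ is a combination of $B^\mu(\sle)$ and $\varrho B^\mu(\pa_\beta)$, since $B(\pa_\alpha)=-\varrho^2B(\pa_\beta)$.

Let $c_1=c/2$. By \eqref{EqCon}, $\Psi$ and $\sB'$ are $O_{\scri}(c_1)$. Equation \eqref{EqSc} then shows $\sB=\mathsf b+O_{\scri}(c_1)$ for a function $\mathsf b(\beta,\omega)$. This limit is small, and is $O(e^{-a|\beta|})$ with all derivatives. It has a full expansion at $I^0$ with exponents in $\Gamma$: write $\mathsf b=\sB-\int_0^{\rho_I}\vartheta\sB\,d\rho_I/\rho_I$ and apply Lemma~\ref{LemmaInt} to $\vartheta\sB$.

The second line of \eqref{EqNP} for $j=0$ yields
\begin{equation}\label{EqSd}
 \cT\Psi_0=\varrho*\pa\Psi+\varrho\,\mathsf b*\pa\Psi+(\sB-\mathsf b)*\pa\Psi+\mathsf b*(\Psi_1,\dots,\Psi_4).
\end{equation}
Here $\cT$ is $\pa_\beta$ plus the terms $\mathsf b*\pa\Psi_0$, with their coefficients frozen at $\scri$. Its principal part is a real vector field, and it commutes with $\vartheta$.

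To keep track of half-integers, assign to $\Psi_j$, $B^\mu(\sle)$, $B^\mu(\pa_\beta)$ the parity of $j$, $i_\mu+1$, $i_\mu$, respectively. Dividing the odd components by $\varrho$ gives components in frames which differ from Cartesian ones by matrices that are smooth on $M$ up to integer powers of defining functions. In Cartesian frames the equations have polynomial coefficients. So the above equations preserve parity if we count $\varrho$ as odd.

We show by induction that $U$ has expansions of every order at $\scri$, with exponents in $\Gamma_0$ for even components and in $\Gamma_0+\half$ for odd ones. This holds for the order $c_1$. Assume it for an order $m\geq c_1$, and put $m'=m+c_1$.

\emph{Step 1.} The right hand side of \eqref{EqSa} has an expansion of order $m'$. By \eqref{EqTest}, so do $\Psi_1,\dots,\Psi_4$. The root $3-j/2$ is an allowed exponent.

\emph{Step 2.} Now the right hand side of \eqref{EqSd} has an expansion of order $m'$. So $G=P(\vartheta)\Psi_0$ satisfies $\cT G=O_{\scri}(m')$ for some $P$ with roots in $\Gamma_0$.

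Near $I^0$, use the defining functions $\rho_0=e^\beta$ and $e^{-2s}$, for which $\pa_\beta=\rho_0\pa_{\rho_0}-\vartheta$. The coefficients of $\cT-\pa_\beta$ have full expansions at $I^0$ with exponents in $\Gamma$. By Lemma~\ref{LemmaInt}, the coefficients $G_{z,l}$ of the expansion of $G$ at $I^0$ satisfy
\[
 (z-\vartheta)G_{z,l}+(l+1)G_{z,l+1}+\sum_{\Re z'<\Re z}A_{z,l}^{z',l'}G_{z',l'}=O_{\scri}(m'),
\]
with b-differential operators $A_{z,l}^{z',l'}$ commuting with $\vartheta$. Proceeding by increasing $\Re z$ and decreasing $l$, we find a polynomial $P_1$ with roots in $\Gamma$ such that $P_1(\vartheta)G_{z,l}=O_{\scri}(m')$ whenever $\Re z<m'$.

Subtract these terms of the expansion of $P_1(\vartheta)G$, cut off to a neighborhood of $I^0$, and call the result $G'$. The subtracted terms are $O_{\scri}(m')$, and $G'=O_{I^0}(m')$. By Lemma~\ref{LemmaInt}, $\cT G'\in\cA^{m',m',0}$. That is, $\cT G'$ and its b-derivatives are bounded by
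\begin{equation}\label{EqBd}
 C_\kappa\la v\ra^{-m'+\kappa}(1+\max(u,0))^{m'}.
\end{equation}
Follow an integral curve of $\cT$ backwards. Since $\mathsf b$ is small and integrable in $\beta$, the function $\beta$ decreases at a rate close to $1$, the function $\zeta$ increases, and $\alpha$ changes by a bounded amount. After a time $O(\alpha)$ the curve reaches $s=C$, where $G'$ and its b-derivatives are $O(\la v\ra^{-m'+\kappa})$. The zeroth order term of $\cT$, and its commutators with $\pa_\alpha$, $\pa_\beta$, and rotations, have coefficients $O(e^{-a|\beta|})$. By Gr\"onwall's inequality, $G'$ and its b-derivatives obey \eqref{EqBd} too. Hence $P_1(\vartheta)P(\vartheta)\Psi_0=O_{\scri}(m')$, as required.

\emph{Step 3.} Equation \eqref{EqSb} now gives an expansion of order $m'$ for $B^\mu(\sle)$, and hence for $\sB'$. Since $\sB'$ has weight $c_1$, the product $\sB*\sB'$ has an expansion of order $m'$. Then \eqref{EqSc} gives one for $B^\mu(\pa_\beta)$. This completes the induction.

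\subsection{Asymptotics at timelike infinity}
Suppose $U$ has an expansion of order $m\geq\delta$ at $I^+$ with exponents in $\Gamma$, which is trivially true for $m=\delta$. Put $m'=m+\delta$. It suffices to prove \eqref{EqTest} for the order $m'$ with \emph{some} weight at $\scri$. Indeed, $P(\rho_+\pa_{\rho_+})U$ has a full expansion at $\scri$ with exponents in $\Re z\geq0$, so Lemma~\ref{LemmaInt} restores the weight $0$.

\emph{The curvature.} The conformal map $(\hat u,\hat v)=(-1/u,-1/v)$ takes a neighborhood of $I^+$ to a truncated cone $\{|\hat x|\leq-\hat t\leq t_0\}$ in Minkowski space. The face $\scri$ becomes the mantle, and $I^+$ becomes the blown-up vertex. The scaling field $\hat S$ of this cone serves as $\rho_+\pa_{\rho_+}$. Near the mantle we take $\rho_+=1/u$, $\rho_I=u/v$, and $\vartheta=\rho_I\pa_{\rho_I}$.

By the conformal covariance of $\cD$ \cite[\S5.7]{PR}, $\psi$ transforms to a spinor field $\hat\psi$ on the cone, and $\cD\psi$ to $\hat f=\hat\cD\hat\psi$. In components, $\hat\psi_j=u^{1+j}v^{5-j}\psi_j$, as can be checked from \eqref{EqNP}. Up to smooth positive factors,
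\[
 \hat\psi_j=\rho_+^{-4}\rho_I^{j/2-3}\Psi_j.
\]
Both $\hat\psi$ and $\hat f$ have full expansions at $\scri$, and the exponents of $\hat\psi_0$ there lie in $\Gamma-3$. Since $\cD\psi$ is quadratic in $U$, the function $\rho_+^5\hat f$ has an expansion of order $m'$ at $I^+$, with exponents in $\Gamma$ and with some weight at $\scri$.

Put $d=m'-4$. We must find a polynomial in $\hat S$, with roots in $\Gamma-4$, which maps $\hat\psi$ to a field of weight $d$ at $I^+$. We may replace $\hat\psi$ by its image under such a polynomial finitely many times. Since $\hat\cD\hat S=(\hat S+1)\hat\cD$, we may therefore assume that $\hat f$ has weight $d-1$ at $I^+$. By Lemma~\ref{LemmaInt}, this weight holds throughout its expansion at $\scri$.

Equations \eqref{EqNP} on the cone give
\begin{equation}\label{EqCone}
\begin{split}
 \vartheta\hat\psi_j&=\rho_IA\hat\psi+\rho_+A\hat f\qquad(1\leq j\leq4),\\
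 (\hat S-\vartheta+1)\hat\psi_0&=A\hat\psi_1+\rho_IA\hat\psi_0+\rho_+A\hat f.
\end{split}
\end{equation}
Here $A$ stands for differential operators on $\Sph^2$ which are smooth in $\rho_I$ and independent of $\rho_+$. Let $\hat\psi_j^{z,l}(\rho_+,\omega)$ be the coefficient of $\rho_I^z(\log\rho_I)^l$. Call $(z,l)$ \emph{singular} unless $z\in\N_0$ and $l=0$. If $(z,l)$ is singular, so are $(z,l+1)$ and $(z-i,l)$ for $i\in\N$.

We arrange that all singular coefficients have weight $d$, proceeding by increasing $\Re z$ and decreasing $l$. First let $j\geq1$. If $z\neq0$, the $(z,l)$ coefficient of the first equation expresses $z\hat\psi_j^{z,l}$ through earlier singular coefficients and $\rho_+\hat f$. If $z=0$, then $l\geq1$, and the $(0,l-1)$ coefficient does the same for $l\hat\psi_j^{0,l}$. The second equation then shows that $(\hat S-z+1)\hat\psi_0^{z,l}$ has weight $d$.

If $\Re z-1\geq d$, integration shows that $\hat\psi_0^{z,l}$ itself has weight $d$. If $\Re z-1<d$ and this coefficient is nonzero, then $z-1\in\Gamma-4$, and we apply $\hat S-z+1$ to $\hat\psi$. The latter case occurs only finitely often.

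By Borel's lemma, there is a field of weight $d$ at $I^+$ whose expansion at $\scri$ consists of exactly the singular terms of $\hat\psi$. Subtract it, and call the result $\hat\psi'$. This field is smooth up to the mantle, away from the vertex. So is $\hat\cD\hat\psi'$, whose expansion at $\scri$ has weight $d-1$ at $I^+$. For Cartesian derivatives on the cone, this means
\[
 |\hat\pa^J\hat\cD\hat\psi'|\lesssim|\hat t|^{d-1-|J|-\kappa}.
\]
The operator $\hat\cD$ has constant coefficients. The energy estimate with the current $Q(\cdot,\pa_{\hat t},\pa_{\hat t},\pa_{\hat t})$, whose flux through the mantle is nonnegative, gives on the slices of the cone
\[
 \|\hat\pa^J\hat\psi'(\hat t)\|_{L^2}\lesssim1+\int_{|\hat t|}^{t_0}t^{d-|J|+\frac12-\kappa}dt\lesssim|\hat t|^{d-|J|+\frac32-\kappa}\qquad(|J|\geq k),
\]
where $k\geq1$ is any integer with $k\geq d+2$. Sobolev embedding on a ball of radius $|\hat t|$ yields $|\hat\pa^J\hat\psi'|\lesssim|\hat t|^{d-|J|-\kappa}$ for $|J|\geq k$. By Euler's identity,
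\begin{equation}\label{EqEuler}
 \hat S(\hat S-1)\cdots(\hat S-k+1)=\sum_{|J|=k}\frac{k!}{J!}(\hat t,\hat x)^J\hat\pa^J.
\end{equation}
So this operator maps $\hat\psi'$ to a field of weight $d$ at $I^+$. Its roots lie in $\Gamma-4$. Thus $\Psi$ has an expansion of order $m'$ with exponents in $\Gamma$.

\emph{The form $B$.} The right hand side of \eqref{EqTr} now has an expansion of order $m'$. Put $\sigma=1/\cosh s$. With $\rho_I^{1/2}$ adjoined, a neighborhood of $I^+$ is the blow-up of $\{0\leq\sigma\leq\sigma_0,\ |p|\leq\sigma_0\}$ at the origin. We may take $\rho_+=(\sigma^2+|p|^2)^{1/2}$ and $\rho_I^{1/2}=\sigma/\rho_+$, so that $\rho_+\pa_{\rho_+}=\sigma\pa_\sigma+p\cdot\pa_p$.

Let $h$ be a component of $B(\pa_{p_i})$ in the standard basis of $\fp$. The Lorentz and the translation components differ from the corresponding parts of $\sB$ by factors $\rho_+^{-e}$, with $e=1$ and $e=2$ respectively, and by matrices which are smooth up to powers of $\rho_I^{1/2}$. We have $\hat K=-(1-\sigma^2)^{1/2}\sigma\pa_\sigma$, and $\sigma\pa_\sigma$ commutes with $\rho_+\pa_{\rho_+}$. After applying to $h$ a polynomial in $\rho_+\pa_{\rho_+}$ with roots in $\Gamma-e$, we may therefore assume that $\sigma\pa_\sigma h$ has weight $d=m'-e$ at $I^+$, and some weight at $\scri$.

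Fix an integer $k>\max(d,0)$. Integrating from $\sigma=\sigma_0$, we get for $|J|\geq k$ and some $C>0$
\[
 |\pa_p^Jh|\lesssim1+\int_\sigma^{\sigma_0}(\sigma'+|p|)^{d-|J|-\kappa}\Bigl(\frac{\sigma'+|p|}{\sigma'}\Bigr)^C\frac{d\sigma'}{\sigma'}\lesssim\rho_+^{d-|J|-\kappa}\rho_I^{-C/2}.
\]
By \eqref{EqEuler} in the variable $p$, the function $\prod_{i=0}^{k-1}(p\cdot\pa_p-i)h$ has weight $d$ at $I^+$. It differs from $\prod_{i=0}^{k-1}(\rho_+\pa_{\rho_+}-i)h$ by b-derivatives of $\sigma\pa_\sigma h$, so the latter function has weight $d$ too. Since $i+e\in\Gamma$, we conclude that $\sB$ has an expansion of order $m'$ with exponents in $\Gamma$. By induction, $U$ has a full expansion at $I^+$.

\subsection{End of the proof of Theorem~\ref{ThmMain}}
We have $E-1=-\sum B^\mu\otimes X_\mu$, where $X_\mu$ is the action of $\cL_{P_\mu}$ on functions. This is a b-vector field with coefficients in $\cC$. So, in a frame of b-vector fields, $E-1$ has index set $\cE_0$ at $I^0$ and exponents in $\Gamma$ at $I^+$.

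Near $\scri$, use the basis \eqref{EqPolar}; then $X_\mu$ has the parity of $i_\mu$. By \S\ref{SsScri}, $E\pa_\alpha$ and $E\pa_\beta$ have exponents in $\Gamma_0$, and $E\sle$ has exponents in $\Gamma_0+\half$. Since $\pa_\alpha,\pa_\beta,\varrho^{-1}\sle$ form a smooth frame of b-vector fields, $E$ has exponents in $\Gamma_0$ at $\scri$.

The function $\det E$ thus has exponents in $\Gamma_0$ at all faces. As $\log\det E\in\cS$, its term of exponent $0$ has no logarithm and is bounded away from zero. A Neumann series shows that $1/\det E$ is polyhomogeneous. Hence $E^{-1}-1$ has the index set at $I^0$, and the exponent sets at $\scri$ and $I^+$, just listed for $E-1$. Finally, $g=\eta(E^{-1}\cdot,E^{-1}\cdot)$, and $(1+t^2+r^2)^{-1}\eta$ is smooth on b-vector fields by \eqref{EqEta}. This proves part (2). \qed

\end{document}
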